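\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\hf}{\mathrm{hf}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\step}[1]{\smallskip\noindent\underline{Step #1:}}

\title{Strongly MDS Convolutional Codes Require Large Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strongly MDS convolutional codes of rate $(n-1)/n$ and degree $\delta$ exist over sufficiently large finite fields, and for fixed $n$ a field with $2^{O(\delta)}$ elements is enough. We show that at least $2^{\delta^{2/3-o(1)}}$ elements are necessary, for every length and in every characteristic. The same bound holds for codes of any rate with a maximum distance profile, in terms of the length of the profile. It also holds for superregular lower triangular matrices, Toeplitz or not, in terms of their order. Whether the exponent $2/3$ can be raised to $1$ remains open.
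\end{abstract}

\section{Introduction}

An MDS block code exists as soon as the field is about as large as the block length. Much less is known for convolutional codes. Gluesing-Luerssen, Rosenthal and Smarandache~\cite{GRS} introduced strongly MDS codes. They proved that such codes with parameters $(n,n-1,\delta)$ exist in every characteristic if the field is large enough \cite[Thm.~3.10]{GRS}, and Hutchinson~\cite{Hu} extended this to all rates. This paper is about how large the field has to be.

We recall the notions involved. Let $\F=\F_q$, and let $\mathcal C\subseteq\F(\!(D)\!)^n$ be a convolutional code of rate $k/n$ and degree $\delta$. Its $j$th column distance $d^c_j$ is the least weight of $(v_0,\dots,v_j)$ over all codewords $\sum_{i\ge0}v_iD^i$ with $v_0\neq0$. Put
\[
 L=\Big\lfloor\frac\delta k\Big\rfloor+\Big\lfloor\frac\delta{n-k}\Big\rfloor,\qquad
 M=\Big\lfloor\frac\delta k\Big\rfloor+\Big\lceil\frac\delta{n-k}\Big\rceil .
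\]
The code has a \emph{maximum distance profile} if $d^c_L=(n-k)(L+1)+1$. It is \emph{strongly MDS} if $d^c_M=(n-k)(\lfloor\delta/k\rfloor+1)+\delta+1$. The two properties coincide when $n-k$ divides $\delta$, and hence always for $k=n-1$.

\begin{defi}[see \cite{GRS}]
A submatrix with row indices $i_1<\dots<i_r$ and column indices $j_1<\dots<j_r$ is \emph{proper} if $j_a\le i_a$ for all $a$. A square lower triangular matrix is \emph{superregular} if all its proper submatrices are nonsingular.
\end{defi}

The codes of \cite{GRS} are built from superregular Toeplitz matrices. Hutchinson, Smarandache and Trumpf~\cite{HST} showed that such a matrix of order $l$ exists over every field with at least $4^l$ elements. For fixed $n$ this gives strongly MDS $(n,n-1,\delta)$-codes with $q=2^{O(\delta)}$; see Lieb~\cite{Li} for further sufficient conditions. In the other direction, Chen~\cite{Ch} obtained $q=\Omega_L(n^{L-1})$ for codes with a maximum distance profile, and Shi, Qiu and Fang~\cite{SQF} obtained superlinear bounds for $L=1$. These results keep $L$ fixed and let $n$ grow. For fixed $n$ and growing degree we know of no published superpolynomial bound. Pudl\'ak~\cite{Pu}, who showed that superregular matrices describe MDS linear tree codes, conjectured that fields of size polynomial in $l$ suffice for them.

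Our main results are the following. All logarithms are to the base $2$.

\begin{theo}\label{T-main}
For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, if a superregular matrix of order $l$ exists over $\F_q$, then
\[
  \log q\ \ge\ c_\varepsilon\, l^{2/3-\varepsilon}.
\]
\end{theo}

\begin{theo}\label{T-codes}
Let $0<\varepsilon<2/3$. If an $(n,k,\delta)$-code over $\F_q$ has a maximum distance profile, then $\log q\ge c_\varepsilon L^{2/3-\varepsilon}$. In particular, every strongly MDS $(n,n-1,\delta)$-code over $\F_q$ satisfies
\[
  q\ \ge\ 2^{\,c_\varepsilon\delta^{2/3-\varepsilon}}.
\]
\end{theo}

Thus Pudl\'ak's conjecture fails, and for fixed $n$ the least field size for strongly MDS $(n,n-1,\delta)$-codes lies between $2^{\delta^{2/3-o(1)}}$ and $2^{O(\delta)}$. We expect the upper bound to have the right form, but we do not prove this.

The proof studies the columns of the Schur complements of a superregular matrix, which we call states. Section~\ref{S2} introduces them and derives Theorem~\ref{T-codes} from Theorem~\ref{T-main}. In Section~\ref{S3} we show that many states on two rows lead to correspondingly many states on any number of rows. In Section~\ref{S4} a sum-product estimate turns this back into a larger supply of states on two rows. In Section~\ref{S5} character sums produce a vanishing proper minor once there are enough states, and an induction completes the proof. The sum-product estimate is proved in the appendix.

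\section{Superregular Matrices and Their States}\label{S2}

We first pass from codes to matrices, and then collect the elementary facts about Schur complements that are used throughout.

\begin{proof}[Proof of Theorem~\ref{T-codes}, given Theorem~\ref{T-main}]
Write a basic parity check matrix as $[A,B]$ with $A$ square. We have $d^c_0=n-k+1$ by \cite[Cor.~2.4]{GRS}, so $A$ is invertible over $\F[[D]]$. Let $g$ be the first column of $A^{-1}B$, and let $h$ be the first entry of $g$. For every polynomial $u$ with $u_0\ne0$, the vector $(-ug^{\mathsf T},u,0,\dots,0)$ is a codeword. Counting weights at the times $0,\dots,L$ gives
\[
 \wt(u)+\wt(hu)+(n-k-1)(L+1)\ge (n-k)(L+1)+1,
\]
that is, $\wt(u)+\wt(hu)\ge L+2$. By \cite[Thm.~3.5]{GRS} this condition is equivalent to superregularity of the lower triangular Toeplitz matrix with first column $(h_0,\dots,h_L)^{\mathsf T}$. Finally, $L\ge\delta$ when $k=n-1$.
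\end{proof}

Codes will not appear in the remaining proofs, and we reuse their letters. Let $T$ be superregular. We call its indices \emph{sites}, so that each site carries a row and a column. The submatrix with rows $R$ and columns $C$ is denoted by $T(R,C)$.

A \emph{pattern} is a pair $P=(R,C)$, possibly empty, for which $T(R,C)$ is proper. Equivalently, $C$ can be matched with $R$ so that no column comes after its row. Hence the union of two patterns without a common row or column is a pattern. A pattern $(i,j)$ with one row and one column is a \emph{pivot}. The Schur complement is
\[
  T/P=T-T(\cdot,C)\,T(R,C)^{-1}\,T(R,\cdot).
\]

\begin{rem}\label{R-schur}
(a) Let $P'=(R',C')$ be a pattern that shares no row and no column with $P$. Then $(T/P)(R',C')$ is nonsingular, since its determinant is, up to sign, a quotient of two proper minors of $T$. Moreover $(T/P)/P'=T/(P\cup P')$.

(b) Suppose that $P$ lies in an interval $I$ of sites. Among the entries with both indices outside $I$, only those with the column before $I$ and the row after $I$ differ in $T$ and $T/P$. So the restriction of $T/P$ to the sites outside $I$ is superregular. Passing to this matrix is called \emph{fixing} $P$.

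(c) Principal submatrices of $T$ are superregular, and so is the reflection of $T$ in its antidiagonal.
\end{rem}

\begin{defi}
Let $j$ be a site and $F$ a set of later sites. A \emph{state} of $j$ on $F$ is a vector $(T/P)(F,j)\in\F^F$, where $P$ lies strictly between $j$ and $\min F$. An interval containing $P$ is said to \emph{produce} the state. All coordinates of a state are nonzero. Its class up to scalars is a \emph{projective state}.
\end{defi}

\begin{defi}
For $s\ge1$ let $\ell(s)$ be the largest order of a superregular matrix over a field with at most $2^s$ elements. For $e\geq1$ let $V(e)$ be the least $l$ with the following property: in every superregular matrix of order $l+2$ over any finite field, some site has at least $2^e$ projective states on the last two sites.
\end{defi}

The first two columns of a superregular matrix have distinct nonzero ratios in the rows $2,3,\dots$. Hence $\ell(s)\le2^s$.

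A nonempty set of words of length $J$ is a \emph{$b$-ary tree} if every proper prefix of a member has exactly $b$ continuations by one letter. No nonzero polynomial of degree less than $b$ vanishes on a $b$-ary tree in $\F^J$. A uniform point of a binary tree lies in a given affine subspace of codimension $d$ with probability at most $2^{-d}$, because on that subspace $d$ of the coordinates are functions of earlier ones.

\begin{lemma}\label{L-tree}
An interval of $J(b+1)$ sites between $j$ and $F$ produces the states $T(F,j)-T(F,C)\xi$, where $C$ is a fixed set of $J$ of its sites and $\xi$ ranges over a $b$-ary tree in $\F^J$.
\end{lemma}

\begin{proof}
Cut the interval into $J$ parts, each consisting of a site $j_a$ and $b$ further sites. Choose $i_a$ among the latter, and take the union $(R,C)$ of the pivots $(i_a,j_a)$. Then $\xi=T(R,C)^{-1}T(R,j)$. Since $T(R,C)$ is triangular, $\xi_a$ is the ratio of the entries $(i_a,j)$ and $(i_a,j_a)$ after the first $a-1$ pivots. Different choices of $i_a$ give different ratios by Remark~\ref{R-schur}(a).
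\end{proof}

For $|F|=J$ these states form the image of a tree under an affine bijection. For $J=1$ and $|F|=2$ they are projectively distinct, and therefore $V(e)\le2^e+3$.

The next lemma is a form of the lex game of Felszeghy, R\'ath and R\'onyai~\cite{FRR}.

\begin{lemma}\label{L-lex}
Let $\beta\ge1$ and $\sigma\ge2$. Let $S$ be a set of words of length $N$ with at most $\sigma$ letters in each position. If $|S|\ge(2\beta)^N\sigma^p$, then the projection of $S$ to some $p$ positions contains a $\lceil\beta\rceil$-ary tree.
\end{lemma}

\begin{proof}
Let $\mathcal D(S)$ be the set of vectors $(d_1,\dots,d_N)$ of positive integers such that $S$ contains a tree with branching $d_j$ in position $j$. Let $S_a$ be the set of suffixes that follow the first letter $a$. Then $(d_1,d')\in\mathcal D(S)$ if and only if $d'\in\mathcal D(S_a)$ for at least $d_1$ letters $a$. So $|\mathcal D(S)|=\sum_a|\mathcal D(S_a)|$, and $|\mathcal D(S)|=|S|$ by induction. At most $(2\beta)^N\sigma^{p-1}$ of these vectors have fewer than $p$ entries of size at least $\beta$. Take one of the others and prune its tree.
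\end{proof}

States can be moved to later rows at a small cost.

\begin{lemma}\label{L-transport}
Let $j$, $N$, $Q$, $F$ be a site, a set of sites, a pattern and a set of sites, lying one after the other, with $|N|\le t(|F|-1)$. Suppose that $j$ has $n_0$ projective states on $N$. Then the patterns $P\cup Q$, with $P$ after $j$ and ending no later than $\max N$, give at least $n_0^{1/(t+1)}$ projective states of $j$ on $F$.
\end{lemma}

\begin{proof}
Split $N$ into $N_1,\dots,N_t$ with $|N_i|<|F|$. Let $P$ give the state $x$ on $N$. Let $X_0$ and $X_i$ be the states on $F$ given by $P\cup Q$ and $P\cup(N_i,N_i)\cup Q$. Then
\[
 X_i=X_0-(T/Q)(F,N_i)\,T(N_i,N_i)^{-1}x_{N_i}.
\]
The vector $X_0$ and the columns of $(T/Q)(F,N_i)$ are linearly independent. So $X_0$ and the class of $X_i$ determine $x_{N_i}$. Consequently the classes of $X_0,\dots,X_t$ determine the class of $x$.
\end{proof}

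\section{States That Avoid Hypersurfaces of Low Degree}\label{S3}

In this section we use $V$ to bound the length of an interval that produces a large set of states on $J$ rows. The point is that the main term of the bound does not depend on $J$. Polynomials have coefficients in the algebraic closure $\Fb$.

We begin with a bound that is efficient for few rows. Its proof is in the spirit of the test sequences of Heintz and Schnorr~\cite{HS}. We use three facts from~\cite{He}:
\begin{itemize}
\item If a variety in $w$-space is defined by polynomials of degree at most $d$, then the degrees of its irreducible components sum to at most $d^w$.
\item The closure of a linear projection of an irreducible variety has no larger degree.
\item A proper irreducible subvariety of degree $d$ lies in a hypersurface of degree at most $d$.
\end{itemize}

\begin{prop}\label{P-seed}
There is an absolute integer constant $C_1$ with the following property. Let $N\ge2$, $e\ge1$ and $|F|=N$. An interval of $N^{C_1}V(N^{C_1}e)$ sites between a site $0$ and $F$ produces a set of states on which no nonzero polynomial of degree less than $2^e$ vanishes.
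\end{prop}

\begin{proof}
Put $e'=N^{C_1}e$. In the interval we place $N$ consecutive \emph{stages}, each consisting of $N$ groups. A group is a site $a$, its \emph{head}, followed by $2N+1$ blocks of $V(e')$ sites.

We go through the blocks from first to last, fixing a pattern and marking a site in each. When we reach a block with head $a$, we apply the definition of $V$ to the reflection of the current principal submatrix on $0$, $a$ and this block. This gives a site $i$ of the block, which we mark. It also gives $\lceil2^{e'}\rceil$ patterns in the block, lying before $i$, for which the entries $(i,0)$ and $(i,a)$ have different ratios. We fix any one of them.

Each sequence of choices yields a superregular matrix $M$ on $0$, the heads, the marked sites and $F$. We identify the index sets of these matrices by their order. For a marked site $i$ with head $a$ put $\nu_i=M(i,0)/M(i,a)$. The vector $\nu$ ranges over a $\lceil2^{e'}\rceil$-ary tree.

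Suppose that $f\ne0$ has degree less than $2^e$ and vanishes on all the states. A \emph{selection} $\sigma$ consists of at most one pivot $(i,a)$ from each stage, where $i$ is marked and $a$ is its head. Each $x_\sigma=(M/\sigma)(F,0)$ is a state. Consider the variety of all pairs $(M,\nu)$ over $\Fb$, with $M$ lower triangular, defined by $\nu_iM(i,a)=M(i,0)$ and by the equations $f(x_\sigma)=0$ with denominators cleared. It has $N^{O(1)}$ variables, and the equations have degree at most $(N+1)2^e$.

We claim that the $\nu_i$ are algebraically dependent on every component that contains a superregular $M$. By the facts quoted above, the tree then lies in a hypersurface of degree at most $((N+1)2^e)^{N^{O(1)}}$. This is less than $2^{e'}$ for a suitable $C_1$, which is a contradiction.

To prove the claim, let $(M,\nu)$ be the generic point of such a component. Then $M$ is superregular. Assume that the $\nu_i$ are independent. We show by induction on $d\le N$ that some selection $\sigma$ from the last $d$ stages makes $x=x_\sigma$ have transcendence degree at least $d$ over $\Fb$. The case $d=N$ contradicts $f(x)=0$.

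For the inductive step we may assume that the locus $Z$ of $x$ has dimension exactly $d<N$. The vectors $(M/\sigma)(F,a)$, for the $N$ heads $a$ of the preceding stage, form a basis. Since $Z$ is smooth at its generic point, one of them, say $y$, is not tangent to $Z$ at $x$. So the line through $x$ in direction $y$ does not lie in $Z$. Among the $2N+1$ elements $\nu_i$ of the group of this head, one is transcendental over $\Fb(x,y)$. Adding the pivot $(i,a)$ to $\sigma$ gives the vector $x-\nu_iy$. A polynomial over $\Fb$ that vanishes at this vector vanishes on the whole line, and in particular at $x$. Thus the locus of $x-\nu_iy$ strictly contains $Z$.
\end{proof}

For many rows we measure size by the Hilbert function. For $S\subseteq\Fb^{\,J}$ let $\hf_t(S)$ be the dimension of the space of functions on $S$ given by polynomials of degree less than $t$. It is at most $|S|$, it does not increase under affine maps, and $\hf_t(S^p)\le\hf_t(S)^p$. A \emph{cone} is a set closed under multiplication by $\Fb$. Part~(b) of the next lemma is a multiplicity argument of the kind used for Kakeya sets and mergers~\cite{DKSS}.

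\begin{lemma}\label{L-hf}
Let $t,u$ be positive integers. Suppose that $\hf_t(Y)\ge n_1$ and $\hf_u(S_y)\ge n_2$ for all $y\in Y$.
\begin{itemize}
\item[(a)] The set $\bigcup_y\{y\}\times S_y$ has $\hf_{t+u}\ge n_1n_2$.
\item[(b)] If the $S_y$ are cones in the same space as $Y$, then $\bigcup_y(y+S_y)$ has $\hf_{tu}\ge n_1n_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose at least $n_1$ points $y_i\in Y$ and polynomials $f_i$ of degree less than $t$ with $f_i(y_i)=1$ and $f_i(y_j)=0$ for $j\neq i$. For each $i$ choose at least $n_2$ polynomials $g_{ij}$ of degree less than $u$ that are independent on $S_{y_i}$. For (a) take the products $f_i(y)g_{ij}(z)$.

For (b) take $f_i(x)^ug_{ij}(x-y_i)$, of degree less than $tu$. Suppose that $\sum_if_i(x)^ug_i(x-y_i)$ vanishes on the union, where $g_i$ is a combination of the $g_{ij}$. Put $x=y_i+\lambda z$ with $z\in S_{y_i}$. All other terms are divisible by $\lambda^u$, and $f_i(x)$ has constant term $1$. So $\lambda^u$ divides $g_i(\lambda z)$, which forces $g_i(z)=0$.
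\end{proof}

\begin{lemma}\label{L-merge}
Fix $J$ and an integer $u\ge2$. Suppose that in every superregular matrix, every interval of $l$ sites between a site and a set of $J$ sites produces states with $\hf_u\ge n_0$. Let $m,t\ge2$, $p=mt$ and $tu^m\le2^e$. Then every such interval of $p(l+2)+p^{C_1}V(p^{C_1}e)$ sites produces states with $\hf_{tu^m}\ge n_0^{mt/(t+1)}$.
\end{lemma}

\begin{proof}
Let $F$ be the set of $J$ sites and $S$ the set of states produced. Divide the interval into an initial block as in Proposition~\ref{P-seed}, then $p$ \emph{heads}, each followed by a block of $l$ sites, and finally a set $R$ of $p$ sites. Split the heads into consecutive sets $C^1,\dots,C^t$ of size $m$, and split $R$ into sets $R^1,\dots,R^t$ of size $m$.

Fix patterns $\omega$ in the blocks that follow the heads, and put $T'=T/\omega$. A pattern in the initial block gives a state $x$ on $R$ and a state $X_0$ on $F$. Adding the pattern $(R^i,C^i)$ gives a state $X_i$ with
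\begin{equation}\label{e-diff}
 X_i-X_0=-T'(F,C^i)\,T'(R^i,C^i)^{-1}x_{R^i}.
\end{equation}
By Proposition~\ref{P-seed}, no nonzero polynomial of degree less than $tu^m$ vanishes on all these $x$. So the set of tuples $(X_i-X_0)_{i\le t}$ has the same $\hf_{tu^m}$ as
\[
 \mathcal D=\bigcup_\omega\ \prod_{i=1}^t\big(\text{column span of $(T/\omega)(F,C^i)$ over }\Fb\big).
\]

The column of a head depends only on its own block and the later ones. Once the later patterns are fixed, it ranges over a set with $\hf_u\ge n_0$. We therefore choose $\omega$ from the last block to the first. Given the patterns of the later sets, $m$ applications of Lemma~\ref{L-hf}(b) show that the union of the spans for $C^i$ is a cone with $\hf_{u^m}\ge n_0^m$. Lemma~\ref{L-hf}(a) now gives $\hf_{tu^m}(\mathcal D)\ge n_0^{mt}$. Since the tuples lie in a linear image of $S^{t+1}$, the assertion follows.
\end{proof}

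For the rest of the paper we fix
\[
  \tfrac32<\gamma<2,\qquad \alpha=\frac{2\gamma-3}6,\qquad\theta=\frac\alpha{24},
\]
so that $\frac32(1+\alpha)<\gamma$. Let $\Lambda(J,e)$ be the least $l$ such that, in every superregular matrix over any finite field, every interval of $l$ sites between a site and a set of $J$ sites produces states with $\hf_{2^e}\ge2^{\theta Je}$.

\begin{prop}\label{P-expand}
There is a constant $K_0=K_0(\gamma)\geq1$ with the following property. Let $A\ge1$, $J\ge2$ and $e\ge K_0\log J$. If $V(e')\le Ae'^{\gamma}$ for $1\le e'\le K_0e$, then
\[
  \Lambda(J,e)\le K_0Ae^\gamma+3(Je)^{1+\alpha}.
\]
\end{prop}

\begin{proof}
Put $b=\lceil J^\alpha\rceil$. By Lemmas~\ref{L-tree} and~\ref{L-hf}(a), an interval of $J(b+1)\le3J^{1+\alpha}$ sites produces states with $\hf_{Jb}\ge b^J$.

Let $\kappa=\lceil1/\alpha\rceil$ and $M^*=e/(2\log Jb)$. For large $K_0$ we have $M^*\ge2^\kappa$. Let $d$ be maximal with $\prod_{i\le d}2^{\kappa i}\le M^*$. Put $m_i=2^{\kappa i}$ for $i<d$, write $M_i=m_1\cdots m_i$, and take $m_d=\lfloor M^*/M_{d-1}\rfloor$. With $t_i=2^i$ and $p_i=m_it_i$ we have
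\[
 M^*/2\le M_d\le M^*,\qquad t_i\le m_i^\alpha,\qquad p_i\le2^{4\kappa i}.
\]

Apply Lemma~\ref{L-merge} with $(m_i,t_i)$ for $i=d,d-1,\dots,1$. Step $i$ multiplies the logarithm of the degree by at most $m_i+i$, and $\prod(1+i/m_i)\le2$. So after step $i$ the degree is at most $2^{e/M_{i-1}}$. Since $\prod t_i/(t_i+1)\ge1/3$, the final set of states satisfies
\[
 \log\hf_{2^e}\ \ge\ \frac{M_dJ\log b}3\ \ge\ \frac{Je\log b}{12\log Jb}\ \ge\ \theta Je .
\]

It remains to count sites. The construction contains at most $M_d^{1+\alpha}\le e^{1+\alpha}$ of the initial intervals and at most $M_{i-1}^{1+\alpha}$ copies of step $i$. Each copy adds $2p_i+p_i^{C_1}V(p_i^{C_1}e/M_{i-1})$ sites. As $M_{i-1}=2^{\kappa i(i-1)/2}$, the ratios $p_i^{C_1}/M_{i-1}$ are bounded in terms of $\gamma$, and the hypothesis on $V$ applies. The steps therefore add at most
\[
 3Ae^\gamma\sum_ip_i^{3C_1}M_{i-1}^{1+\alpha-\gamma}\le K_0Ae^\gamma
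\]
sites.
\end{proof}

\section{Growth of the Number of States}\label{S4}

We now bound $V$ in terms of $\Lambda$. The following result says that $r$ consecutive blocks multiply the logarithm of the number of states by almost $r$.

\begin{prop}\label{P-growth}
There is $c=c(\gamma)\in(0,1)$ such that for every integer $r\ge2$ there are $J$ and $h_0$ with
\[
 V\Big(\frac{crh}{\log r}\Big)\le r\big(\Lambda(J,h)+V(h)+\ell(2rh)+3J\big)
 \quad\text{for all integers }h\ge h_0.
\]
\end{prop}

Two lemmas are needed. The first is a variant of a sum-product theorem of Bourgain~\cite[Thm.~C]{Bo09}. Its proof, given in the appendix, uses the pivot argument of Glibichuk and Konyagin~\cite{GK}; see Murphy and Petridis~\cite{MP} for closely related inverse theorems in arbitrary finite fields. It is essential that $\Y$ may be far smaller than $\X$.

\begin{lemma}\label{L-sp}
There is an absolute constant $C_2$ with the following property. Let $K\ge2$, let $\X,\Y\subseteq\F$ and $\Xi\subseteq\F^*$ be nonempty, and let $\G\subseteq\X\times\Y\times\Xi$. Suppose that
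\[
 |\Y|\ge K^{C_2},\qquad |\X|/K\le|\Xi|\le K|\X|,\qquad|\G|\ge|\X||\Y||\Xi|/K.
\]
Let $\mathcal Z$ be a set of maps $\zeta(\xi)=\lambda\xi+\beta$ with $\lambda\neq0$ that contains the identity. Suppose that
\[
 \big|\{x-\zeta(\xi)y\mid(x,y,\xi)\in\G\}\big|\le K|\X|\quad\text{for each }\xi\in\Xi\text{ and each }\zeta\in\mathcal Z .
\]
Then the slopes $\lambda$ generate a subfield with at most $K^{C_2}|\X|$ elements.
\end{lemma}

The second is a standard uniformization, compare~\cite{ANSTV}.

\begin{lemma}\label{L-unif}
Let $w$ functions on a finite set $\Omega$ be given, and put $\Theta=2^{w+2}(1+\log|\Omega|)^{2^w}$. There is $\Omega'\subseteq\Omega$ with $|\Omega'|\ge|\Omega|/\Theta$ such that, for each tuple of these functions, the nonempty fibers in $\Omega'$ have the same size up to a factor $\Theta$.
\end{lemma}

\begin{proof}
Classify the points by the integer parts of the logarithms of their $2^w$ fiber sizes, and keep the largest class. Whenever a fiber retains less than a fraction $2/\Theta$ of its size in $\Omega$, delete its remaining points. In total at most $2^{w+1}|\Omega|/\Theta$ points are deleted, which is at most half of the class.
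\end{proof}

Under the uniform distribution on $\Omega'$, the conditional entropy $H(f\mid g)$ of two such tuples differs by $O(\log\Theta)$ from the logarithm of the number of values of $f$ on any nonempty fiber of $g$.

\begin{proof}[Proof of Proposition~\ref{P-growth}]
With a small absolute constant $c_0<1$ put
\[
 h'=\theta h/4,\qquad\Delta=c_0h'/\log r,\qquad G=(r-1)\Delta\le rh .
\]
Consider a superregular matrix $T$ with the following parts. First come a site $0$ and a \emph{window} $W_0$ of $J$ sites. Then, for $a=1,\dots,r$, come a site $y_a$, a \emph{rich block} of $\Lambda(J,h)$ sites, a \emph{test block} of $V(h)+\ell(2rh)+4$ sites, and a window $W_a$ of $J$ sites. At the end there are two final sites.

Assume that every site has fewer than $2^{G/3}$ projective states on the final sites. A contradiction will prove the proposition with $c=c_0\theta/24$. Lemma~\ref{L-transport} with $t=2$ shows:
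\begin{equation}\label{e-few}
 \text{each site has at most $2^G$ projective states on any pair of later non-final sites.}
\end{equation}

Put $k_r=1$. Going downwards, let $p_a$ be even and large in terms of $r$ and $k_a$, and put $k_{a-1}=2rp_a$. Let $J$ be large in terms of these numbers and $\theta$, and let $h$ be large in terms of all of them. We prove by induction on $a$:
\begin{equation}\label{e-claim}
 \text{site $0$ has at least $2^{k_aa\Delta}$ projective states on some $N_a\subseteq W_a$ with $|N_a|=k_a+1$.}
\end{equation}
This is trivial for $a=0$, and for $a=r$ it contradicts~\eqref{e-few}. Suppose that it holds for $a-1$ and fails for $a$. Write $k=k_a$, $p=p_a$ and $e=(a-1)\Delta$.

\step1 \emph{The test block generates a large field.}
A \emph{cross ratio} is a quotient $T(i,j)T(i',j')/(T(i,j')T(i',j))$ of nonzero entries. Divide the test block into $V(h)$ sites, one site, two sites, and $\ell(2rh)+1$ sites.

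Some site of the first part has at least $2^h$ projective states on the third part, produced within the first part. Its cross ratio with the column of the second part thus takes at least $2^h$ values. The subfields of size at most $2^{h-2}$ contain fewer than $2^h$ elements altogether. So we can fix a pattern $Q$ after which this cross ratio generates a field of size greater than $2^{h-2}$. We keep the letter $T$ for the new matrix.

The cross ratios of the fourth part do not all lie in a field of size at most $2^{2rh}$. Otherwise we could scale its first column and last row to consist of ones, and obtain a superregular matrix of order $\ell(2rh)+1$ over that field. Adjoining an element outside a field at least doubles the degree. Hence $O(\log r)$ cross ratios of the test block generate a field of size greater than $2^{2rh}$. Let $\Pi$ be the set of positions of the entries they involve, and let $\Gamma$ be the set of rows of these positions. All of $\Gamma$ lies after $Q$.

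\step2 \emph{A family of pairs of states.}
We normalize states so that their coordinate at the last site $*$ of $W_a$ is $1$. A set lying on $n_0$ lines through the origin has $\hf_{2^h}\le2^hn_0$. So the rich block produces at least $2^{\theta Jh/2}$ normalized states of $y_a$ on $W_a$. By~\eqref{e-few} and Lemma~\ref{L-lex} there are a set $F\subseteq W_a\setminus\{*\}$ of $p$ sites and patterns $v$ in the rich block whose normalized states $Y_F$ are distinct and form a $\lceil2^{h'}\rceil$-ary tree.

For each $v$ apply Lemma~\ref{L-transport} to $N_{a-1}$ and $F\cup\{*\}$, with $t=\lceil(k_{a-1}+1)/p\rceil$. As $k_{a-1}e/(t+1)\ge p(e-\Delta)$, we get $\lceil2^{p(e-\Delta)}\rceil$ patterns $u$ before $y_a$ for which the patterns $u\cup v$ give distinct normalized states $X_F$ of site $0$.

Let $\Omega$ be the set of these pairs $(u,v)$. The normalized coordinates $X_j$ and $Y_j$, for $j\in F\cup\Gamma$, are functions on $\Omega$. By~\eqref{e-few} each takes at most $2^G$ values.

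Let $F_1$ and $F_2$ be the first and second halves of $F$. Let $i\in F_1$, $j\in F_2$ and $\pi\in\Pi\cup\{\emptyset\}$. Denote by $Z^{\pi,i}_j$ the $j$th normalized coordinate of the state of site $0$ after the pivots $\pi$ and $(i,y_a)$ have been added to $u\cup v$. For $\pi=(i',j')$ put
\begin{equation}\label{e-mu}
 \mu_\pi=\frac{Y_{i'}\,T(i,j')}{Y_i\,T(i',j')},
\end{equation}
and put $\mu_\emptyset=0$. The pivot $\pi$ subtracts multiples of the fixed column $j'$ from $X$ and $Y$. It turns $Y_i$ into $(1-\mu_\pi)Y_i\ne0$. Performing the second pivot and writing $\xi=X_i/Y_i$, we find
\begin{equation}\label{e-Z}
 Z^{\pi,i}_j=\frac{X_j-\zeta_\pi(\xi)Y_j+\beta'}{\beta''},\qquad
 \zeta_\pi(\xi)=\frac\xi{1-\mu_\pi}+\beta_\pi .
\end{equation}
Here $\beta_\pi$ is a function of $(X_\Gamma,Y_\Gamma,Y_i)$, with $\beta_\emptyset=0$, while $\beta'$ and $\beta''\neq0$ are functions of $(X_\Gamma,Y_\Gamma,X_i,Y_i)$.

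\step3 \emph{Choosing two nearly independent rows.}
We condition on a random sample of rows, as in correlation rounding~\cite{RT}. Apply Lemma~\ref{L-unif} to all the functions $X_j,Y_j,Z^{\pi,i}_j$, and take entropies on $\Omega'$. The error $\log\Theta$ is $o(h)$.

The pair $(X_F,Y_F)$ is injective on $\Omega$. Comparing $\log|\Omega'|$ with the numbers of choices for $v$ and $u$ gives
\[
 H(Y_F)\ge ph'-o(h),\qquad H(X_F\mid Y_F)\ge p(e-\Delta)-o(h).
\]
So for every random variable $U$ with $H(U)\le p\Delta/2$,
\begin{equation}\label{e-sums}
 \sum_{j\in F}H(X_j\mid Y_F,U)\ge p(e-2\Delta),\qquad
 \sum_{j\in F}H(Y_j\mid Y_{<j},U)\ge p(h'-\Delta).
\end{equation}
Each term of the second sum is at most $h'+1$.

Since \eqref{e-claim} fails, any $k$ of the $X_j$ with $j\in F$ have joint entropy less than $k(e+\Delta)$. The same holds for any $k$ of the $Z^{\pi,i}_j$ with $\pi$ and $i$ fixed. A greedy choice therefore gives $I_0\subseteq F$ with $|I_0|<k$ and
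\begin{equation}\label{e-upper}
 H(X_j\mid X_{I_0})\le e+\Delta\quad\text{for all }j\in F.
\end{equation}

Choose $i\in F_1$, $j\in F_2$ and a list $I$ of $k-1$ sites of $F_2$, all independently and uniformly. Put
\[
 U=(X_\Gamma,\,Y_\Gamma,\,X_{I_0},\,X_I,\,Y_I,\,Y_i).
\]
Since $G\le r\Delta$ and $p$ is large, $H(U,X_i)\le p\Delta/2$. Consider the quantities
\begin{align*}
 d_1&=e+\Delta-H(X_j\mid U,X_i,Y_j),& d_2&=e+\Delta-H(X_i\mid U,Y_j),\\
 d_3&=\max\{0,\,h'-H(Y_j\mid U)\},& d_\pi&=H(Z^{\pi,i}_j\mid U,X_i)-H(X_j\mid U,X_i,Y_j).
\end{align*}
They are nonnegative by \eqref{e-upper} and \eqref{e-Z}.

By \eqref{e-sums} and \eqref{e-upper}, the means of $d_1,d_2,d_3$ are at most $6\Delta$. For $d_1$ and $d_3$ we average over $j$. For $d_2$ we average over $i$, noting that $(Y_F,U)$ carries the same information for every $i$.

Next, $Z^{\pi,i}_I$ is a function of $(U,X_i)$. Also, the mean of $H(Z^{\pi,i}_j\mid Z^{\pi,i}_I)$ is at most $e+\Delta$. Indeed, for $k$ independent uniform sites the mean terms in the chain rule are nonincreasing, and their sum is less than $k(e+\Delta)$. So the mean of $d_\pi$ is at most that of $d_1$.

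There are $O(\log r)$ quantities in all. We fix $i,j,I$ for which each of them is $O(\Delta\log r)$, with an absolute constant.

\step4 \emph{The contradiction.}
Restrict to a nonempty fiber of $U$. There the maps $\zeta_\pi$ are fixed. Let $\X,\Y,\Xi,\G$ be the sets of values of $X_j$, $Y_j$, $\xi$ and $(X_j,Y_j,\xi)$. Up to errors $O(\Delta\log r)$, Step~3 gives
\[
 \log|\X|=\log|\Xi|=e,\qquad\log|\Y|\ge h',\qquad\log|\G|=2e+\log|\Y|.
\]
For each $\xi$ and $\pi$, it also gives at most $2^{e+O(\Delta\log r)}$ values of $X_j-\zeta_\pi(\xi)Y_j$.

Thus Lemma~\ref{L-sp} applies with $K=2^{O(\Delta\log r)}=2^{O(c_0h')}$, provided that $c_0$ is small. It shows that all $\mu_\pi$ lie in a subfield of size at most $2^{h'}|\X|\le2^{2rh}$. By~\eqref{e-mu}, a cross ratio of entries at positions in $\Pi$ is the reciprocal of the corresponding cross ratio of the $\mu_\pi$. This contradicts Step~1.
\end{proof}

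\section{Existence of a Vanishing Minor}\label{S5}

A large supply of states does not by itself force a minor to take the particular value zero. In this section we obtain that from a character sum, and then prove Theorem~\ref{T-main}. We write $s=\log q$. For a probability distribution $\mu$ on an abelian group, $\mu^{*k}$ is its $k$-fold convolution, and $\|\mu\|^2=\sum_x\mu(x)^2$.

By~\eqref{e-diff} we control differences of states better than the states themselves. The first lemma transfers information from the differences back to the states. It is similar in purpose to the arithmetic projection inequalities of Katz and Tao~\cite{KT}.

\begin{lemma}\label{L-transfer}
Let $S$ be a subset of a finite abelian group. Let $X_0,\dots,X_t$ be random elements of $S$, not necessarily independent, and let $\nu$ be the law of $(X_i-X_0)_{1\le i\le t}$. Then for all $k,k'\ge1$ there is a distribution $\mu$ on $S$ such that $\rho=\|\mu^{*k}\|^2$ satisfies
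\[
 \rho^{(t+1)(1+k'/k)}\le\|\nu^{*k'}\|^2 .
\]
\end{lemma}

\begin{proof}
Choose $\mu$ to minimize $\rho$, and put $\phi=\mu^{*k}$ and $\phi'=\mu^{*(k-1)}$. Differentiating in the direction of a point mass gives
\[
 \sum_a\phi(a)\phi'(a-x)\ge\rho\quad\text{for every }x\in S.
\]
By Parseval's identity and H\"older's inequality, $\|\phi'\|^2\le\rho^{1-1/k}$. So the distributions $p=\phi^2/\rho$ and $p'=\phi'^2/\|\phi'\|^2$ satisfy $\sum_a\sqrt{p(a)p'(a-x)}\ge\rho^{1/2k}$ for every $x\in S$.

Let $P$ and $P'$ be the images of $p^{\otimes(t+1)}$ and $p'^{\otimes(t+1)}$ under $(a_i)\mapsto(a_i-a_0)$. By the Cauchy--Schwarz inequality on each fiber of this map,
\[
 \sum_a\sqrt{P(a)P'(a-D)}\ge\tau:=\rho^{(t+1)/2k}
\]
for every $D$ in the support of $\nu$. Let $\tilde\nu$ be the reflection of $\nu$. Averaging over $D$ gives $\|\sqrt P*\tilde\nu\|\ge\tau$. Since $\sqrt P$ is a unit vector, Jensen's inequality on the Fourier side yields $\|\sqrt P*\tilde\nu^{*k'}\|\ge\tau^{k'}$.

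On the other hand, this norm is at most $\|\nu^{*k'}\|\sum_a\sqrt{P(a)}$, and
\[
 \sum_a\sqrt{P(a)}\le\Big(\sum_a\sqrt{p(a)}\Big)^{t+1}=\rho^{-(t+1)/2}.
\]
Squaring gives the assertion.
\end{proof}

Given a set $C^0$ of \emph{source} sites, a \emph{combined state} on a later set $F$ is a vector $(T/P)(F,C^0)\lambda$. Here $\lambda\ne0$, and $P$ lies before $F$ and uses no column of $C^0$.

\begin{lemma}\label{L-spread}
Let $1\le t\le k\le s$, $w\ge2s$, $\kappa\ge1$, $k'=\lfloor k/t\rfloor$ and $J=\lfloor(w-s)/k'\rfloor$. Suppose that $T$ consists of an initial part containing the sources, then $tJ$ heads, each followed by a block of $3w$ sites, then a \emph{pool} of sites, and finally a set $W$ of $w$ sites. Suppose that, whichever patterns are fixed in the blocks, the patterns of the initial part give at least $2^{\kappa tJ}$ combined states on some set $R$ of $tJ$ pool sites. Then there is a distribution $\mu$ on the combined states on $W$ with
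\[
 -\log\|\mu^{*k}\|^2\ge(\kappa-1)(w-2s)\Big(\frac t{t+1}\Big)^2 .
\]
\end{lemma}

\begin{proof}
In each block choose independently and uniformly one of the $2^w$ patterns of Lemma~\ref{L-tree} with $b=2$. Call the result $\omega$, and put $T'=T/\omega$. Given $\omega$, choose a pattern of the initial part and a vector $\lambda$ at random, so that the combined state $x$ on $R$ is uniform on at least $2^{\kappa tJ}$ vectors. Split the heads and $R$ into $t$ sets $C^i$ and $R^i$ of size $J$. As in~\eqref{e-diff} we obtain combined states $X_0,\dots,X_t$ on $W$ with
\[
 X_i-X_0=-T'(W,C^i)\,T'(R^i,C^i)^{-1}x_{R^i}.
\]
Let $\nu$ be the law of these differences.

Take $k'$ independent copies, and condition on their patterns $\omega$. The sum of the copies is a linear function of their vectors $x$. If its kernel has dimension $d$, then each value has probability at most $q^d2^{-\kappa tJk'}$. Here $d$ is the sum over $i$ of the rank deficiency of the $k'J$ columns of the copies of $T'(W,C^i)$.

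Reveal these columns copy by copy, from the last head to the first. Each is then a uniform point of an affine bijective image of a binary tree. The span of the earlier columns with the same $i$ has codimension at least $w-k'J\ge s$. So the new column lies in it with probability at most $1/q$. Hence $\E\,q^d\le2^{tJk'}$, and
\[
 \|\nu^{*k'}\|^2\le\max\nu^{*k'}\le2^{-(\kappa-1)tJk'}.
\]
Now apply Lemma~\ref{L-transfer}, using $k'/k\le1/t$ and $Jk'\ge w-2s$.
\end{proof}

\begin{prop}\label{P-end}
For every integer $r\ge2$ there is $K_2=K_2(r,\gamma)$ with the following property. If $s\ge K_2$, then every superregular matrix over $\F_q$ has order less than
\[
 \frac{8r}\theta\ \max_{2\le J\le K_2\sqrt s}\Lambda(J,s/r)+K_2s^{3/2}.
\]
\end{prop}

\begin{proof}
Put $h=s/r$ and
\[
 m=\Big\lceil\frac{3r}\theta\Big\rceil,\quad\eta=\frac\theta{32r},\quad g=\lceil4^{1/\eta}\rceil,\quad t=\Big\lceil\frac{6g}\eta\Big\rceil,\quad b=\Big\lceil\frac{7ms}\eta\Big\rceil,\quad k=\lfloor\sqrt s\rfloor .
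\]
Suppose that $T$ has at least the stated order. We divide it into a left part, a set $W'$ of $b$ sites, a set $W$ of $gb$ sites, and a right part. The two outer parts are described below. Together they contain $2m$ blocks of length $\Lambda(J,h)$ with $J=O_{r,\gamma}(\sqrt s)$, and $O_{r,\gamma}(s^{3/2})$ further sites. So there is room for them.

\step1 \emph{The left part.}
We use Lemma~\ref{L-spread} with $w=gb$, the above $t$, and a pool of $N=mtJ$ sites. The initial part consists of $m$ sources, each followed by a block of $\Lambda(N,h)$ sites.

Fix the patterns in the blocks behind the heads, and then choose patterns in the $m$ initial blocks from last to first. The $N\times m$ matrix formed by the pool rows and the source columns takes at least $2^{\theta Nhm}\ge q^{3N}$ values. Regard its rows as letters from $\F^m$. By Lemma~\ref{L-lex}, its restriction to some set $R$ of $tJ$ rows ranges over a set containing a $q$-ary tree.

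Let $Y$ be uniform on this tree, and let $\lambda$ be uniform on $\F^m$. Given the earlier rows, two independent choices of the row $Y_j$ give the same value $Y_j\lambda$ with probability at most $2/q$. By Jensen's inequality $H(Y_j\lambda\mid Y_{<j},\lambda)\ge s-1$. Thus $H(Y\lambda\mid\lambda)\ge tJ(s-1)$, and for some $\lambda$, necessarily nonzero, $Y\lambda$ takes at least $2^{(s-1)tJ}$ values.

So the lemma applies with $\kappa=s-1$. Each of $2gb/s$, $2s$ and $2gb/t$ is at most $\eta b/3$. We obtain a distribution $\mu$ on the combined states on $W$ with
\begin{equation}\label{e-left}
 \|\mu^{*k}\|^2\le q^{-gb+\eta b}.
\end{equation}

\step2 \emph{The right part.}
It consists of $m$ segments. Each is the reflection of the arrangement in Lemma~\ref{L-spread} with $w=b$, $t=1$ and a pool of $J$ sites. Its initial part is one source and a block of $\Lambda(J,h)$ sites. Thus the $a$th segment ends in its source, which we call the $a$th \emph{sink}. The role of the set $W$ in the lemma is played by $W'$.

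We choose random patterns $v_1,\dots,v_m$ in the segments, from first to last, and multiply each sink row by a random nonzero scalar. Let $y_a\in\F^{W'}$ be the resulting $a$th sink row, restricted to the columns $W'$. It depends only on the choices in the first $a$ segments. The lemma applies with $\kappa=\theta h$, and $(\theta h-1)(b-2s)/4\ge4\eta bs$. So we can arrange that, given the choices in the earlier segments, the law $\mu'$ of $y_a$ satisfies
\begin{equation}\label{e-right}
 \|\mu'^{*k}\|^2\le q^{-4\eta b}.
\end{equation}
Let $Y$ be the $m\times b$ matrix with rows $y_a$.

\step3 \emph{Nonsingularity forces a bias.}
Split $W$ into $b$ groups of $g$ sites. Let $z$ be a random set containing one uniform site from each group, so that $(z,W')$ is a pattern. Let $\Phi_z\colon\F^W\to\F^{W'}$ be the map $x\mapsto T(z,W')^{-1}x_z$.

Let $z'$ be an independent copy of $z$. The map $\Phi_z-\Phi_{z'}$ has rank at least $|z\setminus z'|$. Hence its rank is at least $(1-\eta)b$, except with probability at most $2^bg^{-\eta b}\le2^{-b}$.

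Fix the choices in the right part. Fix also a combined state $x$ on $W$, together with a pattern and a vector $\lambda\neq0$ that give it. After all these patterns and $(z,W')$, the $m\times m$ matrix of sink rows and source columns is nonsingular by Remark~\ref{R-schur}(a). Its product with $\lambda$ equals $x^0-Y\Phi_zx$, where $x^0$ does not depend on $z$. So the random vector $Y\Phi_zx$ misses a point of $\F^m$. Its collision probability is therefore at least $1/(q^m-1)$.

Let $\psi$ be a nontrivial additive character of $\F$. Parseval's identity gives
\[
 \sum_{c\in\F^m\setminus\{0\}}\E_{z,z'}\,\psi\big(cY(\Phi_z-\Phi_{z'})x\big)\ge q^{-m}.
\]
Average this over $Y$ and over an independent $x$ with law $\mu$. The pairs $z,z'$ of small rank contribute at most $q^m2^{-b}\le q^{-m}/2$. So there are $c\ne0$ and a map $\Phi$ of rank at least $(1-\eta)b$ with
\[
 \big|\E_{x,Y}\,\psi(cY\Phi x)\big|\ge q^{-3m}.
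\]
Let $a$ be the last index with $c_a\neq0$. Fix the choices in the first $a-1$ segments so that this bound persists. Then
\begin{equation}\label{e-bias}
 \E_x\big|\E_{y_a}\psi(c_ay_a\Phi x)\big|\ge q^{-3m}.
\end{equation}

\step4 \emph{The bias is too large.}
We apply H\"older's inequality in both variables, as Bourgain does in~\cite{Bo05}. Put $\hat\mu(y)=\E_x\psi(yx)$. Let $\Sigma$ be the sum of $k$ copies of $y_a$ minus the sum of $k$ further copies, all independent. Raising~\eqref{e-bias} to the power $2k$ gives $\E\,\hat\mu(c_a\Sigma\Phi)\ge q^{-6mk}$. Doing so once more gives
\[
 \E\,|\hat\mu(c_a\Sigma\Phi)|^{2k}\ge q^{-12mk^2}\ge q^{-12ms}.
\]
By \eqref{e-right} and the rank of $\Phi$, each value of $c_a\Sigma\Phi$ has probability at most $q^{-3\eta b}$. By \eqref{e-left},
\[
 \sum_y|\hat\mu(y)|^{2k}=q^{gb}\|\mu^{*k}\|^2\le q^{\eta b}.
\]
So the expectation is at most $q^{-2\eta b}\le q^{-14ms}$, a contradiction.
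\end{proof}

The three estimates can now be combined.

\begin{proof}[Proof of Theorem~\ref{T-main}]
Since $\gamma$ may be arbitrarily close to $3/2$, it suffices to find $A$ with $\ell(s)\le As^\gamma$ for all $s\ge1$. We choose $A$ last, large in terms of all other constants.

Suppose that the bound fails. Let $q=2^s$ be the least size of a field that carries a superregular matrix of order greater than $As^\gamma$. As $\ell(s)\le2^s$, the number $s$ is large when $A$ is. By minimality, $\ell(s')\le As'^\gamma$ for $1\le s'<s$.

Choose $r$ so large that $\rho=cr/\log r$ satisfies
\[
 \rho\ge4K_0,\qquad r(K_0+1)(2/\rho)^\gamma\le\tfrac13 .
\]
Let $J$ be given by Proposition~\ref{P-growth}, and put $K_1=3r(4r/\rho)^\gamma$. We claim that
\begin{equation}\label{e-V}
 V(e)\le K_1Ae^\gamma\qquad\text{for }1\le e\le s/K_1 .
\end{equation}
For bounded $e$ this follows from $V(e)\le2^e+3$. Let $e$ be large, and assume the claim up to $e/2$. The integer $h=\lceil e/\rho\rceil\le2e/\rho$ satisfies $K_0h\le e/2$ and $2rh<s$. Propositions~\ref{P-growth} and~\ref{P-expand} give
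\begin{align*}
 V(e)&\le r\big((K_0+1)K_1Ah^\gamma+A(2rh)^\gamma+3(Jh)^{1+\alpha}+3J\big)\\
 &\le\tfrac23K_1Ae^\gamma+O(e^{1+\alpha}).
\end{align*}
The implied constant does not depend on $A$, so \eqref{e-V} follows.

Finally choose an integer $r'\ge K_0K_1$ with $8K_0K_1r'^{\,1-\gamma}/\theta\le1/2$. By~\eqref{e-V}, Proposition~\ref{P-expand} applies with $e=s/r'$ and every $J$ with $2\le J\le K_2(r',\gamma)\sqrt s$. Proposition~\ref{P-end} then bounds the order of our matrix by
\[
 \frac{8r'}\theta K_0K_1A\Big(\frac s{r'}\Big)^\gamma+O\big(s^{3(1+\alpha)/2}\big)\le As^\gamma,
\]
again with an implied constant independent of $A$. This contradicts the choice of $q$.
\end{proof}

\section{Conclusion}

The field in the existence theorem of \cite{GRS} must have at least $2^{\delta^{2/3-o(1)}}$ elements. The obstruction is the triangular shape alone, since our proof uses neither the Toeplitz structure nor any assumption on the characteristic.

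The natural conjecture is that a superregular matrix of order $l$ requires $q\ge2^{\Omega(l)}$, which would match~\cite{HST}. We have not proved this. Nor do we decide the question from \cite{GRS} whether a superregular Toeplitz matrix of order $l\geq5$ always exists over $\F_{2^{l-2}}$.

The exponent $2/3$ arises in Proposition~\ref{P-end}. There the number $b$ must be at least of order $\log q$ for the bias to be visible, and H\"older's inequality allows only $k\approx\sqrt b$ copies. Each copy must then contain about $b/k$ blocks of length about $b$, or about $b^{3/2}$ sites. A better exponent would need a different way of producing the vanishing minor.

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{L-sp}]
Put $n=|\X|$. We write $a\lesssim b$ for $a\le K^{O(1)}b$ with an absolute exponent, and we choose $C_2$ after all these exponents. Let $\mathsf E(U,U')$ be the number of solutions of $u_1+u_1'=u_2+u_2'$ with $u_i\in U$ and $u_i'\in U'$. For sets of size between $K^{-O(1)}n$ and $K^{O(1)}n$, write $U\sim U'$ if $|U+U'|\lesssim n$.

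We use the following standard facts about such sets \cite[Ch.~2]{TV}. Each application changes the exponents by a bounded amount.
\begin{itemize}
\item[(i)] The relation $\sim$ is symmetric and transitive. If boundedly many sets $U_i$ satisfy $U_i\sim U$, then $|\pm U_1\pm U_2\pm\cdots|\lesssim n$. Moreover, $U_1-U_1$ is covered by $\lesssim1$ translates of $U-U$ (Pl\"unnecke--Ruzsa).
\item[(ii)] If $\mathsf E(U,U')\gtrsim n^3$, then $\mathsf E(U,U)\gtrsim n^3$, and $U$ has a subset $U_1$ with $|U_1|\gtrsim n$ and $U_1\sim U_1$ (Balog--Szemer\'edi--Gowers).
\item[(iii)] If $U\sim U$, $U'\sim U'$ and $\mathsf E(U,U')\gtrsim n^3$, then $U\sim U'$.
\end{itemize}
For some $x$ and $\xi$, the set $\G$ contains at least $|\Y|/K$ triples $(x,y,\xi)$. As $\xi\ne0$, the values $x-\xi y$ are distinct, and so $n\ge|\Y|/K^2$.

\step1
Let $\G'\subseteq\G$ with $|\G'|\gtrsim|\G|$, and let $\zeta\in\mathcal Z$ have slope $\lambda$. By the Cauchy--Schwarz inequality there are $\gtrsim n^2|\Y|^2$ pairs $(x,y,\xi),(x',y',\xi)\in\G'$ with
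\[
 x-x'=\zeta(\xi)(y-y').
\]
The pairs with $y=y'$ are negligible, because $|\Y|\ge K^{C_2}$. So there are $\gtrsim|\Y|^2$ pairs $y\ne y'$ with $\gtrsim n^2$ solutions each. Call these pairs \emph{popular} for $\G'$ and $\zeta$. Let $\X'$ and $\Xi'$ be the projections of $\G'$. Every popular pair satisfies
\[
 \mathsf E\big(\X',\lambda(y-y')\Xi'\big)\gtrsim n^3 .
\]

By (ii), $\X'$ has a subset $U_1\sim U_1$ of size $\gtrsim n$. Starting with $\G'=\G$, remove the triples with $x\in U_1$, and repeat as long as half of $\G$ remains. The subsets found are disjoint, so there are $\lesssim1$ of them. One of them therefore carries $\gtrsim|\G|$ triples. Replace $\X$ by it, and then treat $\Xi$ in the same way. We may thus assume that $\X\sim\X$ and $\Xi\sim\Xi$. By (iii), every popular pair now satisfies $\lambda(y-y')\Xi\sim\X$.

\step2
Call $g\in\F$ \emph{good} if $g=0$ or $g\Xi\sim\Xi$. By (i), a bounded number of field operations applied to good elements gives a good element.

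Some $y'$ forms a popular pair, for $\G$ and the identity, with every $y$ in a set $\Y'$ of size $\gtrsim|\Y|$. Fix $b_0\in\Y'-y'$. Then $\B=(\Y'-y')/b_0$ consists of nonzero good elements.

Each $y\in\Y'$ occurs in $\gtrsim n^2$ triples. So Step~1 applies to the triples with $y\in\Y'$ and to any $\zeta\in\mathcal Z$. It gives $y_1\ne y_2$ in $\Y'$ such that $\lambda(y_1-y_2)/b_0$ is good. Since $(y_1-y_2)/b_0\in\B-\B$ is good, every slope $\lambda$ is good.

\step3
Put $U=\Xi-\Xi$, so that $|U|\lesssim n$. For $b\in\B$, some element of $\Xi+b\Xi$ has $\gtrsim n$ representations. Taking differences, we find $\gtrsim n$ elements $w\in U$ with $wb\in U$. By averaging there is a set $W\subseteq U$ with $|W|\gtrsim n$ such that each $w\in W$ has $wb\in U$ for $\gtrsim|\B|$ elements $b\in\B$.

Let $\Sigma$ be the set of sums of five terms $gw$ with $w\in W$ and $g$ good, the exponent in the word ``good'' being fixed large enough for Step~4. We claim that $|\Sigma|\lesssim n$.

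If $g$ is good, then $gU$ is covered by $\lesssim1$ translates of $U$. Hence for $w\in W$ we have $gw(b-b')\in U-U$ for $\gtrsim|\B|^2$ pairs $b\ne b'$ in $\B$. So each element of $\Sigma$ lies in
\[
 \sum_{i=1}^5(b_i-b_i')^{-1}(U-U)
\]
for a fraction $\gtrsim1$ of all choices of $b_i\ne b_i'$ in $\B$. Each of these sets has size $\lesssim n$ by (i). Double counting proves the claim.

\step4
Let
\[
 R=\Big\{\frac{w-w'}{b-b'}\ \Big|\ w,w'\in W,\ b,b'\in\B,\ b\ne b'\Big\}\subseteq\Sigma .
\]
If $z\notin R$, then $(w,b)\mapsto w+zb$ is injective on $W\times\B$. In that case $|W+z\B|=|W||\B|>|\Sigma|$, because $C_2$ is large.

If $z$ is a sum of two elements of $R$, or an element of $R$ times a slope $\lambda$, then $W+z\B\subseteq\Sigma$, and so $z\in R$. Thus $R$ is a vector space over the subfield generated by the slopes. It is nonzero since $|W|\ge2$. That subfield therefore has at most $|R|\lesssim n$ elements.
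\end{proof}

\end{document}
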